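\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\G{\Gamma}
\def\SL{SL_2(\mathbb Z)}
\DeclareMathOperator{\im}{Im}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Denominators of noncongruence cusp forms]
{Denominators of noncongruence cusp forms: an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short elementary proof that a cusp form for a finite index subgroup
of $\SL$ with integral Fourier coefficients is a congruence form. This yields
the theorem of Li and Long, without their hypotheses on the modular curve and
on the dimension of the space of cusp forms.
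\end{abstract}

\maketitle

\section{Introduction}

Write $S_k(\G)$ for the space of weight $k$ cusp forms on the upper half plane
$\mathfrak H$ for a subgroup $\G$ of finite index in $\SL$. Each
$f\in S_k(\G)$ is a power series in $q^{1/\mu}$ for some integer $\mu\ge1$,
where $q=e^{2\pi iz}$. If its coefficients are rational, $f$ is said to have
\emph{bounded denominators} when some nonzero integer multiple of $f$ has
integral coefficients. It is a \emph{congruence form} when it is invariant
under a principal congruence subgroup $\G(M)$. The unbounded denominators
conjecture, which goes back to Atkin and Swinnerton-Dyer \cite{ASD}, predicted
that these two properties are equivalent. In this note we give a new proof of
the following statement.

\begin{theorem}\label{thm:main}
Let $\G$ be any finite index subgroup of $\SL$, let $k\ge2$, and let
$f\in S_k(\G)$ have rational Fourier coefficients. Then $f$ is a congruence
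form if and only if it has bounded denominators.
\end{theorem}

Li and Long \cite[Theorem 1]{LL} proved this when $\dim S_k(\G)=1$ and the
modular curve of $\G$ has a model over $\Q$ on which the cusp $\infty$ is
rational. Their proof uses Scholl's Galois representations and congruences
(assumed there for odd $k$), Serre's modularity conjecture, and the coefficient
bounds of Deligne and Selberg. Kurth and Long \cite{KL} had treated other
special cases $p$-adically. The general statement is due to Calegari, Dimitrov
and Tang \cite{CDT}; see \cite{Fre} for a survey. They combine an arithmetic
holonomy bound, the uniformization of the plane punctured at roots of unity,
Nevanlinna theory, and the congruence subgroup property of $SL_2(\Z[1/p])$. The
holonomy bound now has a short proof \cite[Appendix B]{CDT2}, but the other
three ingredients are still needed in Guo's recent quantitative version
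\cite{Guo}.

None of these results is used below. To show that bounded denominators imply
congruence we need only the maximum principle, Jensen's inequality, the box
principle, Sylow's theorems, quadratic reciprocity, and Dirichlet's theorem
that $\sum 1/p$ diverges over the primes of a reduced residue class. The
argument has two steps. For a prime $p$, the group $\G(p)$ permutes the
$\SL$-conjugates of $f(z/p)$. In \S3 we show that if $f$ has integral
coefficients, then the order of the resulting permutation group is at most a
fixed power of $p$. In \S4 we deduce from this that $f$ is a congruence form.

\medskip

The idea of producing many integral forms from one, and playing them against a
dimension bound obtained from an auxiliary function, is taken from \cite{CDT}.
Lemmas \ref{lem:jensen} and \ref{lem:box} are a crude substitute for the
holonomy bound of that paper, which in turn builds on Andr\'e \cite{And}. What
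is new is the use of all $p$ translates of $f(z/p)$ instead of one dilate for
each prime. As a result any bound polynomial in the level suffices, whereas
\cite{CDT} needs the exact exponent. The effect of matrices of determinant $p$
on noncongruence subgroups was studied by Serre, Thompson \cite{Tho} and Berger
\cite{Ber}. That growth conditions on finite quotients can force a congruence
property is known from Platonov and Rapinchuk \cite{PR} and Lubotzky
\cite{Lub}. Our final choice of a prime imitates the computation of Mennicke
symbols in \cite{BMS}; see also \cite[Theorem 2.2]{B+} for a related use of
translates and Dirichlet's theorem.

\section{Permutation groups attached to $f$}

For a real matrix $\gamma=\smat abcd$ of positive determinant, put
\[
(f|\gamma)(z)=(\det\gamma)^{k/2}(cz+d)^{-k}f(\gamma z).
\]
This is a right action. Fix a nonzero $f\in S_k(\G)$. After replacing $\G$ by
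the intersection of its conjugates, we may suppose that $\G$ is normal in
$\SL$. Set
\[
N=4\,[\SL:\G],\qquad X=\mat1N01,\qquad Y=\mat10N1 .
\]
Every $N$th power in $\SL$ lies in $\G$. In particular $X$ and $Y$ fix $f$, and
we may write $f=\sum_{n\ge1}a(n)q^{n/N}$. Choose $n_0$ with $a(n_0)\ne0$.
From now on $p$ denotes a prime not dividing $Nn_0$, and implied constants
depend only on $f$, $k$ and $N$.

Let $\alpha=\smat100p$ and $g=f|\alpha=p^{-k/2}f(z/p)$. Let
\[
\Omega_p=\{g|\gamma:\gamma\in\SL\},
\]
and let $G_p$ and $H_p$ be the groups of permutations of $\Omega_p$ induced by
$\SL$ and by $\G(p)$, respectively. Thus $G_p$ is transitive and $H_p$ is
normal in $G_p$. The translates
\[
(g|X^j)(z)=p^{-k/2}f\Big(\frac{z+jN}{p}\Big),\qquad 0\le j<p,
\]
have distinct coefficients of $q^{n_0/(Np)}$, so they form a subset
$A_p\subseteq\Omega_p$ with $p$ elements. As usual, $\G^0(p)$ is the subgroup
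of index $p+1$ in $\SL$ consisting of the matrices whose upper right entry is
divisible by $p$.

\begin{lemma}\label{lem:orbit}
{\rm(a)} We have $g|\gamma^N=g$ for all $\gamma\in\G^0(p)$, and
$|\Omega_p|\le N(p+1)$.

{\rm(b)} Every orbit of a subgroup of $H_p$ on $\Omega_p$ has length dividing
$N$.

{\rm(c)} The matrices $X^p$ and $Y^p$ act trivially on $\Omega_p$.
\end{lemma}

\begin{proof}
The map $\gamma\mapsto\alpha\gamma\alpha^{-1}$ induces a homomorphism
$\G^0(p)\to\SL/\G$ whose kernel fixes $g$. Hence the orbit of $g$ under any
subgroup of $\G^0(p)$ has length dividing $N$. This gives (a). It also gives
(b), because $\G(p)$ is contained in $\G^0(p)$ and normal in $\SL$. Finally,
$X^p$ and $Y^p$ are $N$th powers of elements of $\G(p)$, so (b) implies (c).
\end{proof}

The rest of the note is devoted to the following result.

\begin{theorem}\label{thm:main2}
If all $a(n)$ are integers, then $f$ is invariant under $\G(N^2)$.
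\end{theorem}

After clearing denominators, this is one implication of Theorem
\ref{thm:main}. The other is classical, and is quoted in \cite{LL} and
\cite{CDT} as well. For $k\ge2$ the space $S_k(\G(M))$ has a basis with
coefficients in $\Z$ \cite[Theorem 3.52]{Shi}, and a form with rational
coefficients is a rational linear combination of such a basis.

\section{Bounding the order of $H_p$}

We first show that a form which vanishes to very high order at $\infty$ has a
small leading coefficient.

\begin{lemma}\label{lem:jensen}
Let $w$ and $L$ be positive integers. Let $F=\sum_{n\ge1}c(n)q^n$ be
holomorphic on $\mathfrak H$, with $(\im z)^{w/2}|F(z)|\le B$ for all $z$.

{\rm(a)} We have $|c(n)|\le e^{2\pi}Bn^{w/2}$ for all $n$.

{\rm(b)} Suppose that $F\big(z/(Lz+1)\big)=(Lz+1)^wF(z)$, and that the first
nonzero coefficient is $c(m)$ with $m\ge2L$. Then
\[
|c(m)|\le e^{2\pi}B\,(4m)^{w/2}\,e^{-\pi m/L^2}.
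\]
\end{lemma}

\begin{proof}
Part (a) is Cauchy's estimate on the line $\im z=1/n$. For (b), put
$\Phi=F/q^m$, a holomorphic function of $q$ in the unit disc, and
$K=e^{2\pi}Bm^{w/2}$. We have $|\Phi|\le K$ on the line $\im z=1/m$. By the
maximum principle the same holds for $\im z\ge1/m$, and in particular on the
line $\im z=1/(2L)$.

On this last line consider the segment $z=(t-2+i)/(2L)$, $-1\le t\le1$, which
has length $1/L$. There $Lz+1=(t+i)/2$, so $1/4\le|Lz+1|^2\le1/2$, and
$z'=z/(Lz+1)$ satisfies $\im z'\ge1/L$. Hence on the segment
\[
|\Phi(z)|=e^{\pi m/L}\,|Lz+1|^{-w}\,|F(z')|
\le e^{\pi m/L}\cdot2^w\cdot Ke^{-2\pi m/L}=2^wKe^{-\pi m/L}.
\]
Jensen's inequality and the periodicity of $\Phi$ now give
\[
\log|c(m)|\le\int_0^1\log\Big|\Phi\Big(x+\frac i{2L}\Big)\Big|\,dx
\le\log(2^wK)-\frac{\pi m}{L^2}.\qedhere
\]
\end{proof}

From here on we assume that all $a(n)$ are integers. This hypothesis enters
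only through the next lemma. As in the theory of permutation groups, call a
sequence in $\Omega_p$ \emph{irredundant} if each term after the first is moved
by some element of $\SL$ that fixes all the preceding terms. Subsequences of an
irredundant sequence are irredundant, and so are its images under $G_p$.

\begin{lemma}\label{lem:box}
If $\omega_0,\dots,\omega_r$ is an irredundant sequence of elements of $A_p$,
then $r=O(\log p)$.
\end{lemma}

\begin{proof}
Put $\phi_\ell=\omega_\ell/\omega_0$. By induction on $\ell$, the $2^\ell$
squarefree monomials in $\phi_1,\dots,\phi_\ell$ are linearly independent over
$\C$. Indeed, a nontrivial relation would read $P+Q\phi_\ell=0$, where $P$ and
$Q$ are polynomials in $\phi_1,\dots,\phi_{\ell-1}$ and, by the induction
hypothesis, $Q$ is not the zero function. Any element of $\SL$ fixing
$\omega_0,\dots,\omega_{\ell-1}$ would then fix $\omega_\ell=-\omega_0P/Q$,
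contrary to irredundancy. Multiplying by $\omega_0^r$, we see that the products
of $r$ elements of $A_p$ span a space of dimension at least $2^r$.

Let $h(z)=f(Nz)=\sum a(n)q^n$ and $L=(Np)^2$. Up to a constant factor, the
substitution $z\mapsto Npz$ turns the elements of $A_p$ into the functions
$h(z+j/p)$. Since $Y^p$ fixes the former, $\smat10L1$ fixes the latter. The
functions $h(z+j/p)$ have the same span as the subseries
\[
h_s=\sum_{n\equiv s\ (\mathrm{mod}\ p)}a(n)q^n
=\frac1p\sum_{j=0}^{p-1}e^{-2\pi ijs/p}\,h(z+j/p),\qquad 0\le s<p.
\]
As $f$ is a cusp form, $(\im z)^{k/2}|h(z)|$ is bounded by a constant $C\ge1$,
and the same bound holds for each $h_s$. Choose $2^r$ linearly independent
monomials of degree $r$ in the $h_s$. Any linear combination $F$ of them with
coefficients $0,\pm1$ has integral Fourier coefficients, and it satisfies the
growth bound and the transformation law of Lemma \ref{lem:jensen} with $w=kr$
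and $B=(2C)^r$.

There are $2^{2^r}$ distinct combinations with coefficients $0,1$. By Lemma
\ref{lem:jensen}(a), their Fourier coefficients of index at most $2^{r/2}$ are
integers of absolute value at most $\exp(O(r^2))$. The list of these
coefficients therefore takes at most $\exp(O(r^22^{r/2}))$ values. This is less
than $2^{2^r}$ once $r$ exceeds a constant, as we may assume it does. So two
combinations have the same list. Their difference is nonzero, and its first
nonzero coefficient $c(m)$ satisfies $|c(m)|\ge1$ and $m>2^{r/2}$. In
particular $r=O(\log m)$. By Lemma \ref{lem:jensen}(b), either $m<2L$ or
\[
\frac{\pi m}{L^2}\le2\pi+r\log(2C)+\frac{kr}2\log(4m)
=O\big((\log m)^2\big)=O(m^{1/2}).
\]
In both cases $m=O(L^4)$, whence $r=O(\log L)=O(\log p)$.
\end{proof}

Since $A_p$ makes up a fixed proportion of $\Omega_p$, this controls all of
$H_p$.

\begin{cor}\label{cor:order}
The order of $H_p$ divides $N^R$ for some integer $R=O(\log p)$.
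\end{cor}

\begin{proof}
Choose $\omega_1,\omega_2,\ldots\in\Omega_p$ in turn, each moved by some
element of $H_p$ fixing its predecessors, until only the identity of $H_p$
fixes $\omega_1,\dots,\omega_R$. By Lemma \ref{lem:orbit}(b), each successive
stabilizer has index dividing $N$ in the previous one. So $|H_p|$ divides
$N^R$.

As $\sigma$ runs over the transitive group $G_p$, the average number of terms
of $\omega_1|\sigma,\dots,\omega_R|\sigma$ that lie in $A_p$ is
$R\,|A_p|/|\Omega_p|$. By Lemma \ref{lem:orbit}(a) this is at least $R/(2N)$.
Thus $A_p$ contains an irredundant sequence of length at least $R/(2N)$, and
Lemma \ref{lem:box} gives $R=O(\log p)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}

Suppose that $\delta\in\SL$ is congruent to $\smat t00{t^{-1}}$ modulo $p$.
Then
\begin{equation}\label{eq:torus}
\delta^{-1}X\delta=X^{t^{-2}},\qquad \delta^{-1}Y\delta=Y^{t^2}
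\end{equation}
in $SL_2(\Z/p\Z)$, the exponents being read modulo $p$. By Lemma
\ref{lem:orbit}(c), both sides also make sense in $G_p$. Call $p$ \emph{good}
if \eqref{eq:torus} holds in $G_p$ for all such $t$ and $\delta$.

\begin{lemma}\label{lem:good}
Every reduced residue class contains infinitely many good primes.
\end{lemma}

\begin{proof}
The image of $X$ generates a subgroup $U$ of order $p$ in $G_p$. By Corollary
\ref{cor:order}, $|H_p|$ is prime to $p$, so $U$ is a Sylow $p$-subgroup of
$H_pU$. The number $s_p$ of Sylow $p$-subgroups of $H_pU$ divides $|H_p|$ and
is congruent to $1$ modulo $p$.

Suppose that $s_p=1$. In $G_p$, the element $\delta^{-1}X\delta$ lies in the
coset $H_pX^{t^{-2}}$ and has order $p$, so it lies in $U$. As $U\cap H_p$ is
trivial, it equals $X^{t^{-2}}$. The same reasoning applies to $Y$, which is
conjugate to $X^{-1}$ in $\SL$. Hence $p$ is good.

Now let $x$ be large. By Corollary \ref{cor:order} there is one exponent
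$R=O(\log x)$ such that $s_p\mid N^R$ for all $p\le x$. A prime $p\le x$ that
is not good therefore divides $s-1$ for some divisor $s>1$ of $N^R$. If $N$ has
$\nu$ distinct prime factors, there are $O((\log x)^\nu)$ such $s$, and each
$s-1$ has $O(\log x)$ prime factors. So only $O((\log x)^{\nu+1})$ primes up to
$x$ fail to be good, and the sum of the reciprocals of all such primes
converges. The lemma follows from Dirichlet's theorem.
\end{proof}

Each good prime supplies matrices that fix $f$.

\begin{lemma}\label{lem:fix}
Let $p$ be good, and let $\gamma=\smat ab{\pm Np}d\in\SL$ with
$a\equiv d\equiv1\pmod{N^2}$. If $d$ is a $2N$th power modulo $p$ and
$d\not\equiv1\pmod p$, then $f|\gamma=f$.
\end{lemma}

\begin{proof}
We treat the plus sign; for the minus sign, replace $X$ and $Y$ by their
inverses throughout. Write $a=1+N^2u$ and $d=1+N^2v$. The matrices
\[
\alpha^{-1}\gamma\alpha=\mat a{pb}Nd\qquad\text{and}\qquad
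X^uYX^v=\mat a{N(ud+v)}Nd
\]
both have determinant $1$, so they are equal. Thus $ud\equiv-v\pmod p$, and we
have to show that $X^uYX^v$ fixes $g=f|\alpha$.

Since $ad\equiv1\pmod p$, we have $p\nmid u$ and $a\equiv s^{2N}\pmod p$ for
some $s$ prime to $p$. Choose $\eta\in\SL$ congruent to $\smat s00{s^{-1}}$
modulo $p$, and put $\delta=\eta^N$. Then \eqref{eq:torus} holds in $G_p$ with
$t^2\equiv a$ and $t^{-2}\equiv d$. Choose $j$ with $1+N^2uj\equiv0\pmod p$,
that is, $ja\equiv j-1\pmod p$, and put
\[
W=X^uY^j=\mat{1+N^2uj}{Nu}{Nj}1 .
\]
The upper left entry of $W$ is divisible by $p$, so $W\eta W^{-1}$ lies in
$\G^0(p)$, as does $\eta$. By Lemma \ref{lem:orbit}(a), $\delta$ fixes both
$g|W$ and $g$. Therefore
\[
g|X^uY^j=g|\delta^{-1}X^uY^j\delta=g|X^{ud}Y^{ja}=g|X^{-v}Y^{j-1}.
\]
Applying $Y^{1-j}X^v$ to both ends gives $g|X^uYX^v=g$.
\end{proof}

We can now finish the proof of Theorem \ref{thm:main2}. It suffices to show
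that $f$ is fixed by every
\[
\gamma=\mat a{Nb}{Nc}d\in\SL\qquad\text{with } b,c\in\Z
\text{ and } a\equiv d\equiv1\pmod{N^2}.
\]
Multiplying $\gamma$ on the right by a power of $X$ or $Y$ preserves this shape
and does not affect whether $\gamma$ fixes $f$. Multiplication by $Y^j$
replaces $(c,d)$ by $(c+jd,d)$, and multiplication by $X^j$ replaces it by
$(c,d+jN^2c)$. So we may arrange first that $c\ne0$, and then that $d<0$.

As $4\mid N$, we have $|d|\equiv3\pmod4$, so the Jacobi symbol
$\big(\frac{-1}{|d|}\big)$ is $-1$. Since $d$ is prime to $Nc$, there is a sign
$\varepsilon$ with $\big(\frac{\varepsilon c}{|d|}\big)=1$. By Lemma
\ref{lem:good} there is a good prime $p>|d|+1$ with
\[
p\equiv\varepsilon c\pmod{|d|},\qquad p\equiv-1\pmod N .
\]
By the first congruence, after multiplying by a power of $Y$ we may assume that
the bottom row of $\gamma$ is $(\varepsilon Np,d)$. As $d\equiv1\pmod4$,
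quadratic reciprocity gives $\big(\frac dp\big)=\big(\frac p{|d|}\big)=1$. The
second congruence gives $\gcd(2N,p-1)=2$, so $d$, being a square modulo $p$, is
a $2N$th power modulo $p$. Finally, $d\not\equiv1\pmod p$ because $0<1-d<p$.
Lemma \ref{lem:fix} shows that $f|\gamma=f$. This proves Theorem
\ref{thm:main2}, and with it Theorem \ref{thm:main}. \qed

\end{document}
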